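\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title[Log pluricanonical representations via residues]
{Finiteness of log pluricanonical representations via residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\CC}{\mathbb C}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Fujino and Gongyo that log
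pluricanonical representations have finite image. It uses Poincar\'e
residues, a comparison of volumes, and the Jordan--Schur theorem. It needs
no minimal model theory and no canonical bundle formula, and it applies to
all projective sub log canonical pairs, with no semi-ampleness assumption.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The purpose of this paper is to give an elementary proof of the next
theorem. The terms in it are recalled in Definition \ref{B-bir}.

\begin{thm}[{cf.~\cite[Theorem 1.1]{FG}}]\label{main}
Let $(X,\Delta)$ be a projective sub log canonical pair, and let $m$ be a
positive integer for which $m(K_X+\Delta)$ is Cartier. Then the log
pluricanonical representation
$$
\rho_m:\Bir(X,\Delta)\to \GL\bigl(H^0(X,m(K_X+\Delta))\bigr)
$$
has finite image.
\end{thm}

When $\Delta$ is effective and $K_X+\Delta$ is semi-ample, this is the main
theorem of Fujino and Gongyo \cite{FG}, who used it to reduce abundance for
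semi log canonical pairs to abundance for log canonical pairs. Neither
hypothesis enters our argument. What we actually prove is a statement about
differential forms.

\begin{thm}\label{forms}
Let $D$ be a reduced simple normal crossing divisor on a smooth projective
variety $X$, let $m$ be a positive integer, and let $V$ be a linear subspace
of $H^0(X,m(K_X+D))$. Then the group
$$
\{g\in \Bir(X)\mid g^*V=V\}
$$
has finite image in $\GL(V)$.
\end{thm}

Theorem \ref{forms} also applies to open varieties (see Corollary
\ref{open}). The restriction to logarithmic poles cannot be dropped, as the
form $dz$ and the maps $z\mapsto \lambda z$ on $\mathbb P^1$ show.

For smooth $X$ and $\Delta=0$, Theorem \ref{main} is due to Nakamura--Ueno
and Deligne (see \cite{NU} and \cite[Theorem 14.10]{U}). The semi-ample log
canonical case was conjectured by Fujino, who proved it for surfaces
\cite[Section 3]{F}, and Gongyo \cite{G} treated the case
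$K_X+\Delta\sim_{\mathbb Q}0$. We know of two earlier proofs in general. The
proof in \cite{FG} is an induction on dimension. It relies on dlt blow-ups,
hence on the minimal model program, and also on the Kawamata--Viehweg
vanishing theorem, toroidalization, and the canonical bundle formula. The
proof of Hacon and Xu \cite{HX}, written for sufficiently divisible $m$,
combines Gongyo's theorem with the canonical bundle formula and variations
of mixed Hodge structure. Both work with the fibration defined by
$K_X+\Delta$.

Fujino and Xu \cite{FX} deduced from \cite{FG} that, for log canonical pairs
and sufficiently divisible $m$, semi-ampleness can be replaced by the
existence of a good minimal model. The existence of such models has recently
been announced (see \cite{O} and the introduction of \cite{HLS}). This gives
another, much longer, route to removing semi-ampleness for log canonical
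pairs. None of these results is used here.

Our proof looks at one eigenform at a time. After extracting an $m$-th root,
we have a logarithmic top form $\eta$ and a birational map $g$ with
$g^*\eta=\mu\eta$. The nonzero residues of $\eta$ of largest codimension are
holomorphic, so they have finite volume. By considering those of least
volume, we obtain from $g$ a birational self-map of a stratum which rescales
the residue. The classical argument for holomorphic forms then leaves only
finitely many values of $\mu$. The same stratum rules out Jordan blocks,
because a Jordan block would produce a nonzero finite measure on $\CC$
invariant under a nontrivial translation. The Jordan--Schur theorem
completes the proof.

Several ingredients come from earlier work. The root cover, Lemma
\ref{hol}~(i), and the use of a finite volume to exclude Jordan blocks go
back to \cite{NU} and \cite[\S 14]{U}. Allowing all birational maps that
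preserve a space of forms is the idea behind the $\widetilde B$-birational
maps of \cite{FG}. Passing to small log canonical centers, and following
them until one recurs, is the method of \cite{F}, \cite{G}, and Case 1 in
the proof of \cite[Theorem 3.15]{FG}. The birational behavior of iterated
residues is studied by Chambert-Loir, Kontsevich, and Tschinkel \cite{CKT}.
A residue formula with the determinant of Lemma \ref{transport}, together
with its unimodularity for birational maps, appears in the work of Hu, Liu,
and Shen on uniform indices \cite[Section 5]{HLS}. The point of the present
paper is that, if the strata are attached to a single eigenform rather than
to the pair, then residues control both the eigenvalues and the Jordan
blocks, and no fibration is needed.

The paper is organized as follows. Section \ref{prel} fixes notation and
states the classical facts that we use. Section \ref{proof} contains the
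proofs of Theorems \ref{main} and \ref{forms}. Section \ref{appl} gives two
applications.

The ground field is $\CC$, and varieties are irreducible. Hironaka's
resolution of singularities and of indeterminacies is used without further
comment.

\section{Preliminaries}\label{prel}

All the material in this section is standard.

\begin{say}[Pluricanonical forms]
Let $X$ be a variety of dimension $n$, and let $\Bir(X)$ be its group of
birational self-maps. A {\em rational $m$-ple $n$-form} on $X$ is an element
of the one-dimensional $\CC(X)$-vector space
$(\Omega^n_{\CC(X)/\CC})^{\otimes m}$. Such forms can be pulled back by
dominant rational maps between $n$-dimensional varieties. For a nonzero form
$\omega$ we put
$$
\Lambda(\omega)=\{\lambda\in\CC^*\mid g^*\omega=\lambda\omega
\text{ for some } g\in\Bir(X)\}.
$$
This is a subgroup of $\CC^*$. The map $g\mapsto g^*$ reverses the order of
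composition, which does not affect any statement about its image.
\end{say}

\begin{defn}[{cf.~\cite[Definitions 3.1 and 3.2]{F}}]\label{B-bir}
Let $X$ be a normal projective variety, and let $\Delta$ be a
$\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. For a projective
resolution $p:W\to X$, define $\Delta_p$ by
$$
K_W+\Delta_p=p^*(K_X+\Delta),\qquad p_*\Delta_p=\Delta.
$$
The pair $(X,\Delta)$ is {\em sub log canonical} if the coefficients of
every $\Delta_p$ are at most one, and {\em log canonical} if in addition
$\Delta$ is effective. A map $g\in\Bir(X)$ is {\em $B$-birational} if there
are projective resolutions $p,q:W\to X$ with $q=g\circ p$ and
$\Delta_p=\Delta_q$. These maps form the group $\Bir(X,\Delta)$.

Suppose that $m(K_X+\Delta)$ is Cartier. We regard $H^0(X,m(K_X+\Delta))$ as
the space consisting of zero and the rational $m$-ple $n$-forms $\omega$
with $\ddiv\omega+m\Delta\geq 0$. Pull-back by $p$ identifies it with
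$H^0(W,m(K_W+\Delta_p))$. Hence, for $g\in\Bir(X,\Delta)$, the pull-back
$g^*=(p^*)^{-1}q^*$ is an automorphism of $H^0(X,m(K_X+\Delta))$. It is
denoted by $\rho_m(g)$.
\end{defn}

\begin{say}[Strata and residues]\label{res}
An {\em snc pair} $(X,D)$ consists of a smooth projective variety $X$ and a
reduced simple normal crossing divisor $D$, possibly zero. A {\em stratum}
of codimension $r$ is an irreducible component $Z$ of the intersection of
$r$ distinct components of $D$. We count $X$ as the stratum of codimension
zero. The other components of $D$ cut out a divisor $D_Z$ on $Z$, and
$(Z,D_Z)$ is an snc pair whose strata are the strata of $(X,D)$ lying in
$Z$.

Let $\eta\in H^0(X,K_X+D)$. Taking Poincar\'e residues successively along
the $r$ components of $D$ containing $Z$ gives the {\em residue}
$$
\eta_Z\in H^0(Z,K_Z+D_Z).
$$
The order of the components only affects its sign. Near a point of
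$Z\setminus D_Z$, choose analytic coordinates with
$D=\{y_1\cdots y_r=0\}$. If
$$
\eta=\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_r}{y_r}\wedge\beta
$$
with $\beta$ holomorphic, then $\eta_Z=\pm\beta|_Z$. We have $\eta_X=\eta$,
and $(\eta_Z)_{Z'}=\pm\eta_{Z'}$ for strata $Z'\subset Z$.
\end{say}

\begin{say}[Pull-back of logarithmic forms]\label{pull}
By a {\em morphism of snc pairs} $q:(W,E)\to(X,D)$ we mean a surjective
morphism $q:W\to X$ with $\dim W=\dim X=n$ and $q^{-1}(D)\subset E$ as sets.
Choose analytic coordinates $x_j$ centered at $w\in W$ and $y_i$ centered at
$q(w)$ such that
$$
E=\{x_1\cdots x_k=0\},\qquad D=\{y_1\cdots y_r=0\}.
$$
For $i\leq r$, the function $q^*y_i$ has no zeros outside $E$. Thus
$q^*y_i=u_i\prod_{j=1}^kx_j^{a_{ij}}$ with a unit $u_i$ and integers
$a_{ij}\geq 0$. A local section
$$
\eta=f\,\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_r}{y_r}
\wedge dy_{r+1}\wedge\cdots\wedge dy_n
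$$
of $\mathcal O_X(K_X+D)$ therefore has pull-back
\begin{equation}\label{local}
q^*\eta=q^*f\cdot\bigwedge_{i=1}^r
\Bigl(\sum_{j=1}^k a_{ij}\frac{dx_j}{x_j}+\frac{du_i}{u_i}\Bigr)
\wedge q^*(dy_{r+1}\wedge\cdots\wedge dy_n).
\end{equation}
This is a local section of $\mathcal O_W(K_W+E)$. It follows that $q^*$ maps
$H^0(X,m(K_X+D))$ into $H^0(W,m(K_W+E))$ for all $m\geq 1$.
\end{say}

\begin{say}[Volumes]
Let $\theta$ be a nonzero holomorphic $d$-form on a smooth projective
variety $Z$ of dimension $d$. Then
$|\theta|^2=(\sqrt{-1})^{d^2}\theta\wedge\bar\theta$ is a measure on $Z$ for
which proper Zariski closed subsets are null. Its total mass $\vol(\theta)$
is positive and finite. If $\varphi$ is a dominant rational map to $Z$ from
a smooth projective variety of dimension $d$, then $\varphi^*\theta$ is
holomorphic, and a change of variables gives
\begin{equation}\label{degree}
\vol(\varphi^*\theta)=\deg\varphi\cdot\vol(\theta).
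\end{equation}
We allow $d=0$. In that case $\theta$ is a number and $|\theta|^2$ is a
point mass.
\end{say}

Finally, we need one theorem from group theory. Note that it does not
require the group to be finitely generated or to have bounded exponent.

\begin{thm}[{Jordan--Schur, see \cite[\S 36]{CR}}]\label{JS}
Let $G$ be a subgroup of $\GL_N(\CC)$ in which every element has finite
order. Then $G$ has an abelian subgroup of finite index.
\end{thm}

\section{Finiteness of log pluricanonical representations}\label{proof}

We prove two assertions about a single form: its group $\Lambda$ is finite,
and a birational map which rescales it cannot translate a suitable rational
function. We do this for holomorphic forms in \ref{sub-hol}, for logarithmic
forms in \ref{sub-log}, and for log pluricanonical forms in \ref{sub-pluri},
where the second assertion becomes the absence of Jordan blocks.

\subsection{Holomorphic forms}\label{sub-hol}

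Part (i) of the next lemma is classical (cf.~\cite[\S 14]{U}). We include
its proof.

\begin{lem}\label{hol}
Let $Z$ be a smooth projective variety of dimension $d$, and let
$0\neq\theta\in H^0(Z,K_Z)$.
\begin{itemize}
\item[(i)] The group $\Lambda(\theta)$ is finite.
\item[(ii)] Suppose that $h\in\Bir(Z)$, $t\in\CC(Z)$, and $b\in\CC$ satisfy
$h^*\theta\in\CC\theta$ and $h^*t=t+b$. Then $b=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $h\in\Bir(Z)$ satisfy $h^*\theta=\lambda\theta$. By (\ref{degree}), we
have $|\lambda|=1$.

(i) Let $\sigma$ be a field automorphism of $\CC$. The data $(Z,\theta,h)$
are algebraic, and base change by $\sigma$ turns them into data of the same
kind with $\sigma(\lambda)$ in place of $\lambda$. Hence
$|\sigma(\lambda)|=1$ for every $\sigma$.

Take projective resolutions $p,q:W\to Z$ with $q=h\circ p$, so that
$q^*\theta=\lambda p^*\theta$. The Gysin map
$p_*:H^d(W,\mathbb Z)\to H^d(Z,\mathbb Z)$ satisfies $p_*p^*=\id$. Thus
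$$
p_*q^*[\theta]=\lambda[\theta]\quad\text{in } H^d(Z,\CC).
$$
Here $[\theta]\neq0$, because $\int_Z\theta\wedge\bar\theta\neq0$. So
$\lambda$ is an eigenvalue of an integer matrix whose size is the Betti
number $b_d(Z)$. The monic minimal polynomial of $\lambda$ therefore has
integer coefficients and degree at most $b_d(Z)$. All its roots have
absolute value one, so its coefficients are bounded by $2^{b_d(Z)}$. There
are only finitely many such polynomials.

(ii) Suppose that $b\neq0$. Dividing $t$ by $b$, we may assume that $b=1$.
For $j\in\mathbb Z$, put
$$
A_j=\{z\in Z\mid t \text{ is regular at } z \text{ and }
j\leq\operatorname{Re}t(z)<j+1\}.
$$
Up to null sets, the $A_j$ partition $Z$, and $h$ maps $A_j$ bijectively
onto $A_{j+1}$. Since $|\lambda|=1$, the map $h$ preserves the measure
$|\theta|^2$. Hence all the $A_j$ have the same measure, which contradicts
$0<\vol(\theta)<\infty$.
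\end{proof}

\subsection{Logarithmic forms}\label{sub-log}

Throughout this subsection, $(X,D)$ is an snc pair of dimension $n$ and
$0\neq\eta\in H^0(X,K_X+D)$.

\begin{defn}\label{deep}
Let $k\geq0$ be the largest codimension of a stratum $Z$ with $\eta_Z\neq0$.
A stratum $Z$ is {\em $\eta$-deepest} if it has codimension $k$ and
$\eta_Z\neq0$. We write $R_\eta\subset\CC(X)$ for the ring of functions that
are regular at the generic point of every $\eta$-deepest stratum.
\end{defn}

The $\eta$-deepest strata form a nonempty finite set. If $Z$ is one of them,
then $\eta_Z$ has zero residue along every component of $D_Z$, by the
maximality of $k$. So {\em $\eta_Z$ is holomorphic}.

We first lift strata to a birational model, and then push them down by a
second birational morphism.

\begin{lem}\label{lift}
Let $p:(W,E)\to(X,D)$ be a birational morphism of snc pairs, and let $Z$ be
a stratum of $(X,D)$. Then there is a stratum $T$ of $(W,E)$ which $p$ maps
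birationally onto $Z$ and which satisfies
$(p^*\xi)_T=\pm(p|_T)^*\xi_Z$ for all $\xi\in H^0(X,K_X+D)$.
\end{lem}

\begin{proof}
We use induction on the codimension of $Z$. If $Z=X$, take $T=W$. Otherwise,
let $S$ be a component of $D$ containing $Z$, and let $S'$ be its strict
transform, which is a component of $E$. The morphism $p$ is an isomorphism
over the generic point of $S$. Hence $p|_{S'}:S'\to S$ is birational and
$(p^*\xi)_{S'}=(p|_{S'})^*\xi_S$. The support of $p^*(D-S)$ is a union of
components of $E$ other than $S'$. Therefore
$p|_{S'}:(S',E_{S'})\to(S,D_S)$ is a morphism of snc pairs, and the
induction hypothesis applies to it and to $Z\subset S$.
\end{proof}

\begin{lem}\label{transport}
Let $g\in\Bir(X)$ satisfy $g^*\eta=\mu\eta$ with $\mu\in\CC^*$, and let $Z$
be an $\eta$-deepest stratum. Then there are an $\eta$-deepest stratum $Z'$,
a dominant rational map $\varphi:Z\dashrightarrow Z'$, and a nonzero integer
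$c$ such that
\begin{itemize}
\item[(a)] $\mu\,\eta_Z=c\,\varphi^*\eta_{Z'}$, and
\item[(b)] $(g^*t)|_Z=\varphi^*(t|_{Z'})$ whenever $t$ and $g^*t$ both lie
in $R_\eta$.
\end{itemize}
\end{lem}

\begin{proof}
Choose birational morphisms of snc pairs $p,q:(W,E)\to(X,D)$ with
$q=g\circ p$. Let $T$ be the stratum given by Lemma \ref{lift} for $p$ and
$Z$. It has codimension $k$. Since $q^*\eta=\mu p^*\eta$, we have
\begin{equation}\label{nonzero}
(q^*\eta)_T=\pm\mu\,(p|_T)^*\eta_Z\neq0.
\end{equation}

Let $Z'$ be the smallest stratum of $(X,D)$ containing $q(T)$, and let $r$
be its codimension. A general point $w\in T$ lies on exactly $k$ components
of $E$, and $q(w)$ lies on exactly $r$ components of $D$. We compute
$(q^*\eta)_T$ near $w$ by expanding (\ref{local}). Only the terms containing
all of $dx_1/x_1,\dots,dx_k/x_k$ contribute. If $r<k$, there is no such
term. If $r>k$, then $\eta_{Z'}=0$ by the maximality of $k$, so $f$ vanishes
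on $Z'$ and $q^*f$ vanishes on $T$. In both cases $(q^*\eta)_T=0$, contrary
to (\ref{nonzero}). Hence $r=k$, and (\ref{local}) gives
\begin{equation}\label{det}
(q^*\eta)_T=\pm\det(a_{ij})\,(q|_T)^*\eta_{Z'}
\end{equation}
near $w$, and therefore on all of $T$. (For $k=0$ the determinant is $1$.)

By (\ref{nonzero}), the right-hand side of (\ref{det}) is nonzero. Thus
$\det(a_{ij})\neq0$ and $Z'$ is $\eta$-deepest. Moreover, $q|_T:T\to Z'$ is
dominant, since it pulls back a form of top degree to a nonzero form. Put
$\varphi=q|_T\circ(p|_T)^{-1}$. Then (a) follows from (\ref{nonzero}) and
(\ref{det}), with $c=\pm\det(a_{ij})$. The morphisms $p$ and $q$ send the
generic point of $T$ to those of $Z$ and $Z'$, respectively. So we obtain
(b) by restricting the equality $p^*g^*t=q^*t$ to $T$.
\end{proof}

We can now extend Lemma \ref{hol} to logarithmic forms. This is the key
step of the paper.

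\begin{prop}\label{log}
The following hold.
\begin{itemize}
\item[(i)] The group $\Lambda(\eta)$ is finite.
\item[(ii)] Suppose that $g\in\Bir(X)$, $t\in R_\eta$, and $b\in\CC$ satisfy
$g^*\eta\in\CC\eta$ and $g^*t=t+b$. Then $b=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal S$ be the set of those $\eta$-deepest strata $Z$ for which
$\vol(\eta_Z)$ is smallest. Let $g\in\Bir(X)$ satisfy $g^*\eta=\mu\eta$, and
apply Lemma \ref{transport} to any $Z\in\mathcal S$. By (a) and
(\ref{degree}),
\begin{equation}\label{min}
|\mu|^2=c^2\cdot\deg\varphi\cdot\frac{\vol(\eta_{Z'})}{\vol(\eta_Z)}.
\end{equation}
Each of the three factors on the right is at least one, so $|\mu|\geq1$. The
same argument for $g^{-1}$ gives $|\mu|\leq1$. Hence all three factors are
equal to one. In other words, $c=\pm1$, the map $\varphi$ is birational, and
$Z'\in\mathcal S$.

Repeating this construction, we obtain birational maps
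$$
Z_0\overset{\varphi_0}{\dashrightarrow}Z_1
\overset{\varphi_1}{\dashrightarrow}Z_2\dashrightarrow\cdots
$$
with $Z_i\in\mathcal S$ and
$\varphi_i^*\eta_{Z_{i+1}}=\pm\mu\,\eta_{Z_i}$. We have $Z_i=Z_{i+l}$ for
some $i$ and some $l$ with $1\leq l\leq\#\mathcal S$. Call this stratum $Z$,
and put $h=\varphi_{i+l-1}\circ\cdots\circ\varphi_i\in\Bir(Z)$. Then
$$
h^*\eta_Z=\pm\mu^l\,\eta_Z.
$$
Thus $\mu^{2l}\in\Lambda(\eta_Z)$. This group is finite by Lemma
\ref{hol}~(i), and $(Z,l)$ belongs to a finite set which does not depend on
$g$. This proves (i).

In the situation of (ii), both $t$ and $g^*t=t+b$ lie in $R_\eta$. By (b),
we have $\varphi_j^*(t|_{Z_{j+1}})=t|_{Z_j}+b$ for all $j$. Hence
$h^*(t|_Z)=t|_Z+lb$, and Lemma \ref{hol}~(ii) gives $b=0$.
\end{proof}

\subsection{Log pluricanonical forms}\label{sub-pluri}

We pass from $m=1$ to arbitrary $m$ by extracting a root.

\begin{prop}\label{pluri}
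Let $(X,D)$ be an snc pair, let $m\geq1$, and let
$0\neq\omega\in H^0(X,m(K_X+D))$.
\begin{itemize}
\item[(i)] The group $\Lambda(\omega)$ is finite.
\item[(ii)] There are no $g\in\Bir(X)$, $\lambda\in\CC^*$, and
$\omega'\in H^0(X,m(K_X+D))$ such that $g^*\omega=\lambda\omega$ and
$g^*\omega'=\lambda\omega'+\omega$.
\end{itemize}
\end{prop}

\begin{proof}
Put $K=\CC(X)$, and write $\omega=f\alpha^{\otimes m}$, where $f\in K^*$ and
$\alpha$ is a rational form of top degree. Choose $s$ in an algebraic
closure $\overline K$ with $s^m=f$. By resolving the normalization of $X$ in
the field $K(s)$, we obtain a morphism of snc pairs $\pi:(Y,F)\to(X,D)$ with
$\CC(Y)=K(s)$. Put $\eta=s\,\pi^*\alpha$. By \ref{pull}, the form
$\eta^{\otimes m}=\pi^*\omega$ lies in $H^0(Y,m(K_Y+F))$. Hence
$\eta\in H^0(Y,K_Y+F)$.

Let $g\in\Bir(X)$ satisfy $g^*\omega=\lambda\omega$. Extend $g^*:K\to K$ to
an automorphism $\tau$ of $\overline K$, and write $g^*\alpha=J\alpha$ with
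$J\in K^*$. Then $\tau(s)^mJ^m=\lambda s^m$. So $\mu=\tau(s)J/s$ satisfies
$\mu^m=\lambda$, and in particular $\mu\in\CC^*$. It follows that
$\tau(K(s))=K(s)$. Thus $\tau$ defines $\widetilde g\in\Bir(Y)$ with
$$
\pi\circ\widetilde g=g\circ\pi,\qquad \widetilde g^{\,*}\eta=\mu\eta.
$$

(i) We have just seen that every element of $\Lambda(\omega)$ is the $m$-th
power of an element of $\Lambda(\eta)$. The latter group is finite by
Proposition \ref{log}~(i).

(ii) Suppose that also $g^*\omega'=\lambda\omega'+\omega$, and put
$t=\pi^*(\omega'/\omega)\in\CC(Y)$. Then
$\widetilde g^{\,*}t=t+\lambda^{-1}$. Let $Z$ be an $\eta$-deepest stratum of
$(Y,F)$. Since $\eta_Z\neq0$, the form $\eta$ generates
$\mathcal O_Y(K_Y+F)$ at the generic point of $Z$. On the other hand,
$t\,\eta^{\otimes m}=\pi^*\omega'$ is a section of
$\mathcal O_Y(m(K_Y+F))$ by \ref{pull}. So $t$ is regular at the generic
point of $Z$. Thus $t\in R_\eta$, which contradicts Proposition
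\ref{log}~(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Let $G\subset\GL(V)$ be the image in question. By Proposition
\ref{pluri}~(ii), no element of $G$ has a Jordan block of size greater than
one. By Proposition \ref{pluri}~(i), each eigenvalue of an element of $G$
lies in a finite subgroup of $\CC^*$. So every element of $G$ has finite
order.

By Theorem \ref{JS}, the group $G$ has an abelian subgroup $A$ of finite
index. The elements of $A$ are diagonalizable and commute, so $V$ has a
basis $\omega_1,\dots,\omega_N$ of common eigenvectors. Then $A$ embeds in
$\Lambda(\omega_1)\times\cdots\times\Lambda(\omega_N)$, which is finite by
Proposition \ref{pluri}~(i). Hence $G$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a projective resolution $p:W\to X$ such that $D=\Supp\Delta_p$ has
simple normal crossings. Since $(X,\Delta)$ is sub log canonical, we have
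$\Delta_p\leq D$. Thus $p^*$ identifies $H^0(X,m(K_X+\Delta))$ with
$$
V=H^0(W,m(K_W+\Delta_p))\subset H^0(W,m(K_W+D)).
$$
Under this identification, $\rho_m(g)$ is the pull-back by
$p^{-1}\circ g\circ p\in\Bir(W)$. Theorem \ref{forms} now applies.
\end{proof}

\begin{rem}
In applications to semi log canonical pairs, $X$ is a finite disjoint union
of normal projective varieties. Theorem \ref{main} remains true in that
case. Indeed, the maps preserving every component form a subgroup of finite
index in $\Bir(X,\Delta)$, and the image of this subgroup lies in the
product of the finite groups attached to the components.
\end{rem}

It may be useful to compare this section with \cite[Section 3]{FG}. There,
finiteness is deduced from Burnside's theorem, which requires a uniform
bound on the orders of the elements. That bound comes from a simultaneous
resolution of the family of all root covers \cite[Proposition 3.8]{FG}.
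Theorem \ref{JS} makes uniformity unnecessary. The passage from the kawamata
log terminal case to the log canonical case, which occupies
\cite[Theorems 3.11 and 3.15]{FG} and uses the machinery listed in the
introduction, is replaced by the local formula (\ref{det}) and the
comparison of volumes (\ref{min}).

\section{Applications}\label{appl}

We first recover the finiteness theorem of Fujino and Gongyo for pairs of
log general type, by the same deduction as theirs.

\begin{cor}[{\cite[Corollary 3.13]{FG}}]
If $(X,\Delta)$ is a projective sub log canonical pair and $K_X+\Delta$ is
big, then $\Bir(X,\Delta)$ is finite.
\end{cor}

\begin{proof}
For $m$ sufficiently large and divisible, the ratios of nonzero elements of
$H^0(X,m(K_X+\Delta))$ generate the field $\CC(X)$. An element of the kernel
of $\rho_m$ fixes these ratios, so it is the identity. We conclude by
Theorem \ref{main}.
\end{proof}

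The next statement was proved in \cite{FX} for sufficiently divisible $m$,
assuming that $(X,D)$ has a good minimal model. A birational self-map of a
variety $U$ is called {\em proper} if both projections from the closure of
its graph in $U\times U$ are proper. Every automorphism is of this kind.

\begin{cor}[{cf.~\cite[Theorems 1.7 and 1.8]{FX}}]\label{open}
Let $(X,D)$ be an snc pair and put $U=X\setminus D$. For every $m\geq1$, the
group of proper birational self-maps of $U$ acts on $H^0(X,m(K_X+D))$
through a finite group.
\end{cor}

\begin{proof}
Let $g$ be such a map, and take projective resolutions $p,q:W\to X$ with
$q=g\circ p$. Properness gives $p^{-1}(U)=q^{-1}(U)$. We may assume that the
complement $E$ of this open set is a simple normal crossing divisor. If
$\omega\in H^0(X,m(K_X+D))$, then $p^*g^*\omega=q^*\omega$ lies in
$H^0(W,m(K_W+E))$ by \ref{pull}. Since $p_*E=D$, we get
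$g^*\omega\in H^0(X,m(K_X+D))$. The same holds for $g^{-1}$, so Theorem
\ref{forms} applies with $V=H^0(X,m(K_X+D))$.
\end{proof}

\end{document}
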